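\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\Sbar}{\overline S}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\OB}{\mathcal O\mathbb B_{\mathrm{dR},\log}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
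\DeclareMathOperator{\Spec}{Spec}

\title{On Kato's Finiteness Conjecture for heights of motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kato conjectured that a number field carries only finitely many semistable motives of given type and bounded height. We prove this for the motives occurring in any algebraic family. The main step is to show that the height of a fibre agrees, up to a logarithmic error, with the Weil height attached to the Griffiths bundle.

\medskip
\noindent\textbf{Keywords.} Heights of motives, Griffiths bundle, integral $p$-adic Hodge theory

\noindent\textbf{Mathematics Subject Classification.} 11G50; 14D07; 14F30
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over a number field, and fix an integer $w\geq0$. The Hodge filtration defines the line
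\begin{equation}\label{eq:line}
\bigotimes_r\big(\det\gr^rH^w_{\dR}(X)\big)^{\otimes r}.
\end{equation}
Hodge theory gives this line a norm at each infinite place, and $p$-adic Hodge theory gives it a norm at each finite place. Its Arakelov degree $h(X)$ is the \emph{height} of the motive $H^w(X)$, introduced by Kato \cite{Kat14}. We use Koshikawa's normalisation \cite{Kos15}, in the form which is invariant under field extensions; see Section \ref{sec:heights}. If $X$ is an abelian variety and $w=1$, this is the stable Faltings height.

The definition makes no reference to equations for $X$. It is therefore a basic problem to decide whether $h$ is a height in the usual sense: if $X$ moves in a family, is $h(X)$ comparable to a Weil height of the parameter?

There are two reasons to want such a comparison. It is needed in order to apply Diophantine geometry to motives, as in the programme of \cite{Kat18}. It is also the natural route to the following conjecture from \cite{Kat14}, which Kato proposed as a way of extending Faltings' proof of the Tate conjecture beyond abelian varieties.

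\paragraph{Finiteness Conjecture.}
{\em Fix a number field $K$, a weight, a collection of Hodge numbers and a real number $c$. Up to isomorphism, there are only finitely many pure motives with integral coefficients over $K$ which have this weight and these Hodge numbers, semistable reduction, and height at most $c$.}

\bigskip

For abelian varieties, both the comparison and the finiteness go back to Faltings \cite{Fal83}. Koshikawa \cite{Kos15} studied the other half of Faltings' argument, the behaviour of the height under isogenies. The local norms were computed by Bhatt, Morrow and Scholze \cite{BMS18} and by \v Cesnavi\v cius and Koshikawa \cite{CK19} when there is a smooth, respectively semistable, model with torsion free cohomology. As far as we know, neither the comparison nor the finiteness, nor even a lower bound for $h$, was known for a general family of higher weight.

By a \emph{family} we mean a smooth projective morphism $f\colon X\to S$ with geometrically connected fibres, where $S$ is of finite type over a number field $K\subseteq\Qb\subseteq\C$. The family is \emph{prepared} if $S$ is the complement of a simple normal crossings divisor in a smooth geometrically connected projective variety $\Sbar$, and the local monodromies of $R^wf_*\Q$ are unipotent. Every family becomes prepared after stratifying the base and taking finite \'etale covers. For a prepared family, the lines \eqref{eq:line} extend canonically to a line bundle $\Lambda$ on $\Sbar$, the \emph{Griffiths bundle}. It is semiample by a theorem of Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT25}, so it has a Weil height $h_\Lambda\geq0$.

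\medskip

\noindent{\bf\large The content of the paper.}
Our first result solves the comparison problem in every weight.

\begin{thmA}\label{thm:A}
Let $f\colon X\to S$ be a prepared family. Then there is a constant $C$ such that
$$|h(X_s)-h_\Lambda(s)|\leq C\log\big(2+h_\Lambda(s)\big)\quad\text{for all }s\in S(\Qb).$$
\end{thmA}

There is no hypothesis on the degree of $s$ or on the reduction of $X_s$. The logarithm is needed already for elliptic curves.

We deduce the Finiteness Conjecture for the members of a family. Here motives are taken with respect to absolute Hodge cycles, and $H^w(X_s)$ carries the lattice given by integral cohomology modulo torsion. We say that it has \emph{semistable reduction} if, for every finite place $v$ and every prime $\ell$ not below $v$, the inertia group at $v$ acts unipotently on the $\ell$-adic realisation.

\begin{thmA}\label{thm:B}
Let $f\colon X\to S$ be any family over $K$. Then $h(X_s)$ is bounded from below on $S(\Qb)$, and for all $c$ and $d$ the following holds.
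\begin{enumerate}
\item[(i)] The points $s\in S(\Qb)$ with $[K(s):K]\leq d$ and $h(X_s)\leq c$ give only finitely many isomorphism classes of integral Hodge structures $H^w(X_s)$.
\item[(ii)] The points $s\in S(K)$ with $h(X_s)\leq c$ give only finitely many isomorphism classes of integral motives $H^w(X_s)$ over $K$ with semistable reduction.
\end{enumerate}
\end{thmA}

This applies, for instance, to all smooth subvarieties of bounded degree in a given projective space. It does not prove the Finiteness Conjecture in full, since motives with given Hodge numbers need not come from finitely many families.

When a Torelli theorem is available, we obtain finiteness of the varieties themselves.

\begin{corA}\label{cor:C}
Let $n\geq1$ and $e\geq3$ with $(n,e)\neq(2,3)$, and let $w=n$. Up to isomorphism over $\Qb$, there are only finitely many smooth hypersurfaces of degree $e$ in $\mathbb P^{n+1}$ which have bounded height and are defined over number fields of bounded degree.
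\end{corA}

For a polarised variety $X$, let $h_r(X)$ be the Arakelov degree of the single line $\det\gr^rH^w_{\dR}(X)$. If $X$ has dimension $n=w$ and trivial canonical bundle, then $h_n(X)$ is the degree of the line of volume forms. In a prepared family these lines extend to the \emph{Hodge bundle} $\lambda$, the moduli part of the canonical bundle formula.

\begin{corA}\label{cor:D}
Let $f\colon X\to S$ be a prepared family whose fibres have dimension $n=w$ and trivial canonical bundle. Then there are a Weil height $h_\lambda\geq0$ and a constant $C$ such that
$$|h_n(X_s)-h_\lambda(s)|\leq C\log\big(2+h_\lambda(s)\big)\quad\text{for all }s\in S(\Qb).$$
The points $s$ of bounded degree with $h_n(X_s)\leq c$ give only finitely many varieties $X_s$ up to isomorphism over $\Qb$.
\end{corA}

\medskip

\noindent{\bf\large Sketch of the proof.}
As in \cite{Fal83}, we compare two norms on the same line, place by place. At infinity the required estimate is classical. The difficulty lies at the finite places: the norm is defined separately for each fibre, in terms of a Galois representation, and it must be controlled uniformly when the point is highly ramified or close to the boundary.

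In Proposition \ref{pro:good} we show that for almost all primes the two norms are equal at all points. This uses semistable reduction over a base of arbitrary dimension, together with \cite{CK19}.

At the remaining primes we use no integral models. Lemma \ref{lem:period} bounds the lattice of a fibre in terms of the denominators of finitely many terms of a $p$-adic period matrix and of its inverse. By the work of Diao, Lan, Liu and Zhu \cite{DLLZ23a}, suitably normalised period matrices extend across the boundary on perfectoid covers of $\Sbar$. Compactness then gives the uniform bound of Proposition \ref{pro:bad}.

Finally, semiampleness allows us to measure the error by $h_\Lambda$ itself, rather than by an ample height on $\Sbar$. This matters when the period map has fibres of positive dimension.

\medskip

\noindent{\bf\large A refinement.}
The comparison holds for each graded piece separately, and then it needs no positivity. Let $\delta_r$ be the canonical extension to $\Sbar$ of the line bundle with fibres $\det\gr^rH^w_{\dR}(X_s)$.

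\begin{thmA}\label{thm:E}
Let $f\colon X\to S$ be a prepared family with a relative polarisation, and let $h_A\geq0$ be an ample height on $\Sbar$. Then there is a constant $C$ such that
$$|h_r(X_s)-h_{\delta_r}(s)|\leq C\log\big(2+h_A(s)\big)\quad\text{for all $r$ and all }s\in S(\Qb).$$
\end{thmA}

\section{Preliminaries}

Weil heights are absolute and logarithmic. We write $\C_p$ for the completion of $\Qb_p$, with $|p|=p^{-1}$, and we set $\C_\infty=\C$. The letter $C$ denotes a constant which is independent of the point $s$ and may change from line to line.

\subsection{Breuil--Kisin--Fargues modules}

Fix a prime $p$. Let $\Ainf=W(\OO_{\C_p}^\flat)$, with its Frobenius $\varphi$ and Fontaine's map $\theta\colon\Ainf\to\OO_{\C_p}$. Choose a compatible system $\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ of primitive roots of unity, and set
$$\mu=[\varepsilon]-1\quad\text{and}\quad\xi=\mu/\varphi^{-1}(\mu).$$
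Then $\xi$ generates $\ker\theta$, and $\theta(\varphi^{-1}(\mu))=\zeta_p-1$. In the discrete valuation ring $\BdR^+$, the elements $\xi$ and $\varphi^i(\mu)$ for $i\geq0$ are uniformisers, and the elements $\varphi^i(\xi)$ for $i\geq1$ are units. By \cite[Proposition 5.1.3]{Fon94}, for every $k\geq0$ we have
\begin{equation}\label{eq:fontaine}
\{a\in\Ainf\mid\varphi^i(a)\in\xi^k\BdR^+\text{ for all }i\geq0\}=\mu^k\Ainf.
\end{equation}

A \emph{Breuil--Kisin--Fargues module} is, in this paper, a finite free $\Ainf$-module $M$ with a $\varphi$-semilinear bijection $M[1/\xi]\to M[1/\varphi(\xi)]$. The following theorem of Fargues is \cite[Lemma 4.26 and Theorem 4.28]{BMS18}.

\begin{thm}\label{thm:fargues}
Breuil--Kisin--Fargues modules are equivalent to pairs $(T,\Xi)$, where $T$ is a finite free $\Z_p$-module and $\Xi$ is a $\BdR^+$-lattice in $T\otimes\BdR$. The module $M=M(T,\Xi)$ satisfies
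$$M[1/\mu]=T\otimes\Ainf[1/\mu]\quad\text{and}\quad M\otimes_{\Ainf}\BdR^+=\Xi,$$
and its Frobenius is induced by $1\otimes\varphi$.
\end{thm}

The equivalence respects direct sums and duals. Note that $M/\xi M$ is an $\OO_{\C_p}$-lattice in the $\C_p$-vector space $\Xi/\xi\Xi$. The next lemma locates this lattice. Its first step is the argument used for full faithfulness in \cite[Remark 4.29]{BMS18}.

\begin{lem}\label{lem:period}
Let $M=M(T,\Xi)$. Let $t=(t_j)$ be a basis of $T$ and let $u=tP$ be a basis of $\Xi$, where $P$ is an invertible matrix over $\BdR$. Assume that for some integers $b,c\geq0$ all entries of $P$ and of $P^{-1}$ lie in
$$p^{-c}\xi^{-b}\Ainf+\xi^{b+1}\BdR^+.$$
Let $E\subseteq\Xi/\xi\Xi$ be the $\OO_{\C_p}$-span of the classes of the $u_j$. Then
$$p^{b+c}E\subseteq M/\xi M\subseteq p^{-b-c}E.$$
\end{lem}

\begin{proof}
\emph{Step 1.}
We claim that if $z\in T\otimes\Ainf[1/\mu]$ and $\varphi^i(z)\in\Xi$ for all $i\geq0$, then $z\in M$.

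Let $(m_j)$ be a basis of $M$. The matrix of Frobenius in this basis is invertible over $\Ainf[1/\varphi(\xi)]$. Hence the matrix of its $i$-th iterate is invertible over $\Ainf[1/(\varphi(\xi)\cdots\varphi^i(\xi))]\subseteq\BdR^+$, and $(\varphi^i(m_j))_j$ is a basis of $\Xi$. Write $z=\mu^{-k}\sum a_jm_j$ with $a_j\in\Ainf$. The assumption on $z$ now says that $\varphi^i(a_j)\in\xi^k\BdR^+$ for all $i$ and $j$. The claim follows from \eqref{eq:fontaine}.

\medskip

\emph{Step 2.}
Since $t=uP^{-1}$, we have
\begin{equation}\label{eq:inclusion}
\xi^b(T\otimes\BdR^+)\subseteq\Xi.
\end{equation}
By the assumption on $P$ there are elements $x_j\in\xi^{-b}(T\otimes\Ainf)$ such that
$$x_j-p^cu_j\in\xi^{b+1}(T\otimes\BdR^+)\subseteq\xi\Xi.$$
Set $z_j=\varphi^{-1}(\mu)^bx_j$. Then $z_j$ lies in $T\otimes\Ainf[1/\mu]$ and in $\Xi$. For $i\geq1$ we have
$$\varphi^i(z_j)\in\varphi^{i-1}(\mu)^b\,\varphi^i(\xi)^{-b}\,(T\otimes\Ainf)\subseteq\xi^b(T\otimes\BdR^+),$$
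so $\varphi^i(z_j)\in\Xi$ by \eqref{eq:inclusion}. Thus $z_j\in M$ by Step 1. The class of $z_j$ in $\Xi/\xi\Xi$ is $(\zeta_p-1)^bp^cu_j$, and $\zeta_p-1$ divides $p$. This gives the first inclusion.

\medskip

\emph{Step 3.}
The dual bases of $T^\vee$ and $\Xi^\vee$ are related by the transpose of $P^{-1}$, which satisfies the same assumption. By Step 2 we obtain $p^{b+c}E^\vee\subseteq(M/\xi M)^\vee$, and this is the second inclusion.
\end{proof}

\subsection{Canonical extensions}\label{sub:canonical}

Let $f\colon X\to S$ be a prepared family and let $D=\Sbar\setminus S$. We denote by $\HH$ Deligne's canonical extension of $R^wf_*\Omega^\bullet_{X/S}$ \cite{Del70}. It is the vector bundle on $\Sbar$ on which the Gauss--Manin connection has logarithmic poles with nilpotent residues. The Hodge filtration extends to a filtration of $\HH$ by subbundles \cite{Sch73}, and by uniqueness all these bundles are defined over $K$. We set
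$$\delta_r=\det\gr^r\HH\quad\text{and}\quad\Lambda=\bigotimes_r\delta_r^{\otimes r}=\bigotimes_{r\geq1}\det\Fil^r\HH.$$
Over $S$, the connection induces linear maps $\kappa_r\colon\gr^r\HH\to\gr^{r-1}\HH\otimes\Omega^1_S$.

A relative polarisation defines, through the Lefschetz decomposition, a flat polarisation of $R^wf_*\Q$. This gives the Hodge metric $\|\cdot\|_H$ for each embedding of $K$ into $\C$. For part (i) of the following result see \cite[\S5]{CKS86} and \cite[\S5]{Kol85}. Part (ii) is the curvature formula of \cite{Gri70}.

\begin{thm}\label{thm:hodge}
\begin{enumerate}
\item[(i)] Let $e$ be a generator of $\delta_r$ and $q$ an equation of $D$ near a point of $D(\C)$. Then, on a small neighbourhood of this point,
$$\big|\log\|e\|_H\big|\leq C\log\big(2+\big|\log|q|\big|\big).$$
\item[(ii)] The Chern form of $(\det\Fil^r\HH,\|\cdot\|_H)$ on $S(\C)$ is semipositive. It vanishes on a tangent vector if and only if $\kappa_r$ does.
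\end{enumerate}
\end{thm}

We also need the two main semiampleness theorems of \cite{BFMT25}; see also \cite{HLS26}.

\begin{thm}\label{thm:semiample}
Let $f\colon X\to S$ be a prepared family.
\begin{enumerate}
\item[(i)] The Griffiths bundle $\Lambda$ is semiample.
\item[(ii)] If the fibres have dimension $n=w$ and trivial canonical bundle, then $\lambda=\Fil^n\HH$ is semiample.
\end{enumerate}
\end{thm}

Part (ii) is a case of the b-semiampleness of the moduli part, which is represented here by $\lambda$; see \cite[\S8.4]{Kol07}. Semiampleness over $\C$ implies semiampleness over $K$.

\subsection{Semistable morphisms}

A morphism $\pi\colon Y\to V$ of smooth projective varieties is \emph{semistable} if there is a simple normal crossings divisor $W\subseteq V$ such that $\pi^{-1}(W)$ has simple normal crossings, $\pi$ is smooth over $V\setminus W$, and in suitable \'etale local coordinates adapted to these divisors $\pi$ is given by
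$$t_j=\prod_{i\in I_j}x_i$$
for disjoint nonempty sets $I_j$. Such a morphism is log smooth and saturated.

The following was conjectured by Abramovich and Karu \cite{AK00} and proved in \cite{ALT18}.

\begin{thm}\label{thm:ALT}
Let $Y_0\to V_0$ be a surjective morphism of projective varieties over $\Qb$ with geometrically integral generic fibre. Then there are a projective alteration $V\to V_0$ and a projective modification $Y$ of the main component of $Y_0\times_{V_0}V$ such that $Y\to V$ is semistable.
\end{thm}

For a semistable morphism, the sheaves $R^i\pi_*\Omega^\bullet_{Y/V}(\log)$ are locally free for all $i$, and their Gauss--Manin connections have logarithmic poles with nilpotent residues \cite{Ste76,Ill90,IKN05}.

\subsection{Logarithmic period sheaves}\label{sub:period}

Let $f\colon X\to S$ be a prepared family, and extend scalars to a finite extension of $\Q_p$. The local system $\LL=R^wf_*\Z_p/\text{torsion}$ extends to the Kummer \'etale site of the log adic space $(\Sbar^{\mathrm{an}},D)$ \cite{DLLZ23b}. On the pro-Kummer \'etale site there are period sheaves $\OB^+\subseteq\OB$, which carry a logarithmic connection. The following is contained in \cite[\S\S3.2, 3.4 and 4.1]{DLLZ23a}; the unipotence of the local monodromies is used here.

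\begin{thm}\label{thm:DLLZ}
Scholze's relative de Rham comparison isomorphism \cite{Sch13} on $S^{\mathrm{an}}$ extends to an isomorphism
$$\widehat\LL\otimes_{\widehat\Z_p}\OB\simeq\HH\otimes_{\OO}\OB$$
on the pro-Kummer \'etale site of $(\Sbar^{\mathrm{an}},D)$, compatible with the connections.
\end{thm}

We recall the local structure of these sheaves from \cite[\S\S2.3 and 2.4]{DLLZ23a}. Let $U$ be an affinoid, \'etale over $\Sbar^{\mathrm{an}}$, with a toric chart given by coordinates $T_1,\dots,T_m$. Let $\widetilde U\to U$ be obtained by extending scalars to $\Qb_p$, extracting all roots of the $T_j$, and trivialising all the $\LL/p^k$. Then $\widetilde U$ is log affinoid perfectoid, with associated perfectoid $\C_p$-algebra $(R,R^+)$, and the following holds.
\begin{enumerate}
\item[(a)] Let $\Ainf(R^+)=W(R^{\flat+})$. The ring $\BdR^+(R)$ is the $\xi$-adic completion of $\Ainf(R^+)[1/p]$, and the ring of horizontal sections in $\OB(\widetilde U)$ is $\BdR(R)=\BdR^+(R)[1/\xi]$.
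\item[(b)] We have $\OB^+(\widetilde U)=\BdR^+(R)[[y_1,\dots,y_m]]$, where $y_j\in\Fil^1$ and $\nabla y_j=d\log T_j$.
\item[(c)] Every point $s\in U(\Qb_p)$ outside $D$ lifts to a $\C_p$-point of $\widetilde U$. Pullback to this point is a filtered ring homomorphism $\OB(\widetilde U)\to\BdR$. It sends $\OB^+(\widetilde U)$ to $\BdR^+$, it sends $\Ainf(R^+)$ to $\Ainf$, and on $\OO(U)$ it is evaluation at $s$. It turns Theorem \ref{thm:DLLZ} into the comparison isomorphism of $X_s$.
\end{enumerate}

\section{Heights of motives}\label{sec:heights}

In this section we define the heights and compute the local lattices in the presence of a good model.

\begin{dfn}\label{dfn:lattice}
Let $X$ be a smooth projective variety over $\Qb_p$. Let $T$ be $H^w_{\text{\'et}}(X,\Z_p)$ modulo torsion. By the comparison isomorphism, $\Xi=H^w_{\dR}(X)\otimes_{\Qb_p}\BdR^+$ is a lattice in $T\otimes\BdR$. The \emph{de Rham lattice} of $X$ is
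$$\DD(X)=M(T,\Xi)/\xi M(T,\Xi)\subseteq H^w_{\dR}(X)\otimes_{\Qb_p}\C_p.$$
\end{dfn}

This is the lattice of \cite[\S8]{CK19}. For a semistable Galois representation it is generated by the lattice obtained from the Breuil--Kisin module, which is the one used in \cite{Kos15}.

\begin{dfn}\label{dfn:height}
Let $X$ be a polarised smooth projective variety over a number field $L$. For each embedding $\sigma\colon L\to\C_p$ with $p\leq\infty$, we define a norm $\|\cdot\|_\sigma$ on $\det\gr^rH^w_{\dR}(X)$. If $p=\infty$, it is the Hodge norm. If $p<\infty$, we intersect $\DD(X_\sigma)$ with the Hodge filtration, and take the determinant of the $r$-th graded piece as the unit ball. For any nonzero $e\in\det\gr^rH^w_{\dR}(X)$ we set
$$h_r(X)=-\frac1{[L:\Q]}\sum_{p\leq\infty}\ \sum_{\sigma\colon L\to\C_p}\log\|e\|_\sigma.$$

The height $h(X)$ is defined by the same formula for the line \eqref{eq:line}. At finite places we use the tensor product of the norms above. At infinity we use Kato's norm. Namely, by Hodge symmetry the tensor product of the line \eqref{eq:line} with its conjugate is $(\det H^w(X_\sigma,\C))^{\otimes w}$, and $\|e\|_\sigma^2$ is the absolute value of the ratio of $e\otimes\bar e$ to an integral generator.
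\end{dfn}

The sums are finite by Lemma \ref{lem:logsmooth} below, applied to a smooth model at almost all primes. They do not depend on $e$ by the product formula, and they do not change when $L$ is enlarged.

\begin{rem}\label{rem:normalisation}
Kato's norm does not depend on the polarisation. The Hodge norm of an integral generator of $\det H^w(X_\sigma,\C)$ is the square root of the absolute value of the discriminant of the polarisation form, and this takes finitely many values in a family. Hence in any polarised family we have
\begin{equation}\label{eq:sum}
h(X_s)=\sum_r r\,h_r(X_s)+O(1).
\end{equation}
Other conventions for powers of $2\pi$ change $h$ by a constant which depends only on the weight and the Hodge numbers.
\end{rem}

\begin{lem}\label{lem:summand}
Let $\nu\colon Y\to X$ be a birational morphism of smooth projective varieties over $\Qb_p$. Then $\DD(X)=(\nu^*)^{-1}\DD(Y)$.
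\end{lem}

\begin{proof}
Descend $\nu$ to a finite extension of $\Q_p$. On integral \'etale cohomology, $\nu_*$ is a Galois equivariant left inverse of $\nu^*$. The lattice $\Xi=D_{\dR}(T[1/p])\otimes\BdR^+$ is functorial in the Galois module $T$. Thus the pair $(T,\Xi)$ of $X$ is a direct summand of that of $Y$, and we conclude by Theorem \ref{thm:fargues}.
\end{proof}

The following is \cite[Theorem 8.7]{CK19}.

\begin{thm}\label{thm:CK}
Let $L$ be a finite extension of $\Q_p$, and let $\mathcal Y$ be a proper flat $\OO_L$-scheme with generic fibre $Y$. Assume that \'etale locally $\mathcal Y$ is \'etale over schemes of the form
$$\Spec\OO_L[x_0,\dots,x_n]/(x_0\cdots x_k-\varpi),$$
where $\varpi$ is a nonzero nonunit. If $H^w_{\log\dR}(\mathcal Y/\OO_L)$ and $H^{w+1}_{\log\dR}(\mathcal Y/\OO_L)$ are free, then
$$\DD(Y_{\Qb_p})\cap H^w_{\dR}(Y)=H^w_{\log\dR}(\mathcal Y/\OO_L).$$
\end{thm}

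We need this for slightly more general models.

\begin{lem}\label{lem:logsmooth}
Let $L$ be a finite extension of $\Q_p$, and give $\Spec\OO_L$ its standard log structure. Let $\mathcal Y\to\Spec\OO_L$ be a projective, log smooth and saturated morphism of Zariski fs log schemes, where the log structure is trivial on the generic fibre $Y$. If all the modules $H^i_{\log\dR}(\mathcal Y/\OO_L)$ are free, then
$$\DD(Y_{\Qb_p})=H^w_{\log\dR}(\mathcal Y/\OO_L)\otimes_{\OO_L}\OO_{\C_p}.$$
\end{lem}

\begin{proof}
Since the morphism is saturated, the hypotheses and both sides of the equation are unchanged by finite extensions of $L$. After such an extension, by \cite[Theorem 1.8]{Sai04} there is a projective log \'etale modification $\rho\colon\mathcal Y'\to\mathcal Y$, given by a subdivision of the fan, such that $\mathcal Y'$ is semistable. It is an isomorphism over $Y$. We have $R\rho_*\OO_{\mathcal Y'}=\OO_{\mathcal Y}$ by \cite[Theorem 11.3]{Kat94}, and the sheaves of logarithmic forms on $\mathcal Y'$ are the pullbacks of those on $\mathcal Y$. Hence $\mathcal Y$ and $\mathcal Y'$ have the same logarithmic de Rham cohomology.

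Theorem \ref{thm:CK} applies to $\mathcal Y'\otimes\OO_{L'}$ for every finite extension $L'$ of $L$. Therefore the two lattices in the statement have the same intersection with $H^w_{\dR}(Y)\otimes\Qb_p$. This subspace is dense, and lattices are open and closed, so the two lattices are equal.
\end{proof}

\section{Comparison with Weil heights}\label{sec:comparison}

This section contains the two local results, Propositions \ref{pro:good} and \ref{pro:bad}, followed by the proofs of Theorems \ref{thm:E} and \ref{thm:A}.

Throughout, $f\colon X\to S$ is a prepared family with a relative polarisation. We spread $\Sbar$ out to a projective scheme over $\OO_K[1/N]$, and $\HH$ to a vector bundle on it, filtered by subbundles. We are free to enlarge $K$ and $N$. Given $p\nmid N$ and an embedding $K\to\Qb_p$, every point $s\in S(\Qb_p)$ extends to an integral point of this model. Pulling back $\HH$ gives an $\OO_{\C_p}$-lattice
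$$\HH^+_s\subseteq H^w_{\dR}(X_s)\otimes\C_p.$$

\begin{pro}\label{pro:good}
After enlarging $K$ and $N$, we have $\DD(X_s)=\HH_s^+$ for every $p\nmid N$, every embedding $K\to\Qb_p$ and every $s\in S(\Qb_p)$.
\end{pro}

\begin{proof}
\emph{Step 1.}
Let $V_0\subseteq\Sbar_{\Qb}$ be an irreducible closed subvariety which meets $S$. By Noetherian induction, it suffices to prove the statement for the points of some dense open subset of $V_0\cap S$.

Apply Theorem \ref{thm:ALT} to a compactification of the restriction of $f$ to $V_0\cap S$. We obtain a semistable morphism $\pi\colon Y\to V$ and a morphism $\iota\colon V\to\Sbar$ with image $V_0$. There is a dense open subset $V^\circ\subseteq\iota^{-1}(S)\setminus W$ over which we have a morphism
$$\nu\colon Y|_{V^\circ}\to X\times_SV^\circ$$
that is birational on each fibre. The set $\iota(V^\circ)$ contains a dense open subset of $V_0$. So it is enough to treat the points $s=\iota(v)$ with $v\in V^\circ(\Qb_p)$.

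\medskip

\emph{Step 2.}
Set $\HH'=R^w\pi_*\Omega^\bullet_{Y/V}(\log)$. Over $V^\circ$ we have horizontal maps
\begin{equation}\label{eq:split}
\iota^*\HH\xrightarrow{\ \nu^*\ }\HH'\xrightarrow{\ \nu_*\ }\iota^*\HH
\end{equation}
whose composition is the identity. At the generic point of any prime divisor on $V$, both bundles have a logarithmic connection with nilpotent residue. For $\iota^*\HH$ this holds because the residue is a linear combination of commuting nilpotent endomorphisms. By the functoriality of canonical extensions, the maps \eqref{eq:split} extend in codimension $1$. They extend to all of $V$, since $V$ is smooth and the sheaves are locally free.

\medskip

\emph{Step 3.}
Enlarge $K$ and $N$ so that $\pi$, $\iota$ and the maps \eqref{eq:split} extend to projective models over $\OO_K[1/N]$, the model of $\pi$ being log smooth and saturated. On this model, $R\pi_*\Omega^\bullet(\log)$ is a perfect complex whose formation commutes with base change. Its cohomology sheaves are locally free in characteristic zero, so after enlarging $N$ they are locally free. In particular, they commute with base change.

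Now let $p\nmid N$, and let $v\in V^\circ(L)$ for a finite extension $L$ of $\Q_p$. Then $v$ extends to an $\OO_L$-point of the model of $V$. As $v\notin W$, this is a morphism of log schemes for the standard log structure on $\Spec\OO_L$. The pullback $\mathcal Y_v$ of the model of $Y$ satisfies the hypotheses of Lemma \ref{lem:logsmooth}. Hence $\DD(Y_v)$ is the lattice $\HH'^{+}_v$ defined by the model of $\HH'$. By Lemma \ref{lem:summand}, and since the splitting \eqref{eq:split} is defined on the model, for $s=\iota(v)$ we obtain
$$\DD(X_s)=(\nu^*)^{-1}\DD(Y_v)=(\nu^*)^{-1}\HH'^{+}_v=\HH_s^+.\qedhere$$
\end{proof}

\begin{pro}\label{pro:bad}
Fix any prime $p$ and an embedding $K\to\Qb_p$. Let $U$ be an affinoid as in \S\ref{sub:period}, on which $\HH$ has a basis $e=(e_j)$. For $s\in U(\Qb_p)$, let $E_s$ be the $\OO_{\C_p}$-span of the $e_j(s)$. Then there is an integer $k$ such that
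$$p^kE_s\subseteq\DD(X_s)\subseteq p^{-k}E_s$$
for all $s\in U(\Qb_p)$ outside $D$.
\end{pro}

\begin{proof}
We use the notation and the facts (a)--(c) from \S\ref{sub:period}.

\medskip

\emph{Step 1.}
We first replace $e$ by a horizontal basis, as in \cite[\S7]{Sch13}. By (b), the module $\HH(U)\otimes\OB^+(\widetilde U)$ is free over the power series ring $\BdR^+(R)[[y_1,\dots,y_m]]$, and it carries an integrable connection with respect to the derivations $\partial/\partial y_j$. Since $\BdR^+(R)$ is a $\Q$-algebra, Taylor's formula gives a horizontal basis
$$u=eG,\qquad G\equiv1\pmod{(y_1,\dots,y_m)},$$
where $G$ is an invertible matrix over $\OB^+(\widetilde U)$.

Let $t$ be a basis of $\widehat\LL$ on $\widetilde U$. By Theorem \ref{thm:DLLZ} we have $u=tP$ for an invertible matrix $P$ over $\OB(\widetilde U)$. Both $u$ and $t$ are horizontal, hence so are the entries of $P$ and of $P^{-1}$. By (a), these entries lie in $\BdR(R)$.

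\medskip

\emph{Step 2.}
Choose $b\geq0$ such that $\xi^bP$ and $\xi^bP^{-1}$ have entries in $\BdR^+(R)$. We have
$$\BdR^+(R)/\xi^{2b+1}=\Ainf(R^+)[1/p]/\xi^{2b+1}.$$
Therefore there is an integer $c\geq0$ such that all entries of $P$ and of $P^{-1}$ lie in
\begin{equation}\label{eq:denominators}
p^{-c}\xi^{-b}\Ainf(R^+)+\xi^{b+1}\BdR^+(R).
\end{equation}

\medskip

\emph{Step 3.}
Let $s\in U(\Qb_p)$ be a point outside $D$, and specialise at a lift of $s$ as in (c). Let $(T,\Xi)$ be the pair attached to $X_s$ in Definition \ref{dfn:lattice}. Then $t(s)$ is a basis of $T$, and $e(s)$ is a basis of $\Xi$. The matrix $G(s)$ is invertible over $\BdR^+$ and congruent to $1$ modulo $\xi$. Thus
$$u(s)=e(s)G(s)=t(s)P(s)$$
is a basis of $\Xi$, and its class modulo $\xi$ spans $E_s$. By \eqref{eq:denominators}, the matrix $P(s)$ satisfies the hypothesis of Lemma \ref{lem:period} with the integers $b$ and $c$, which do not depend on $s$. The proposition follows with $k=b+c$.
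\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Choose $K$ and $N$ as in Proposition \ref{pro:good}. We define reference metrics $\|\cdot\|'_\sigma$ on $\delta_r$. For $p\nmid N$ we use the model of $\HH$, for $p\mid N$ we use any model metric, and at infinity we use any smooth metric on $\Sbar(\C)$. These metrics define a Weil height $h_{\delta_r}$. For $s\in S(L)$ we have
\begin{equation}\label{eq:difference}
h_r(X_s)-h_{\delta_r}(s)=\frac1{[L:\Q]}\sum_{p\leq\infty}\ \sum_{\sigma\colon L\to\C_p}\epsilon_\sigma(s),\quad\text{where}\quad\epsilon_\sigma=\log\frac{\|\cdot\|'_\sigma}{\|\cdot\|_\sigma}.
\end{equation}

If $p$ is a prime not dividing $N$, then $\epsilon_\sigma=0$ by Proposition \ref{pro:good}.

Let $p\mid N$, and fix one of the finitely many embeddings $K\to\Qb_p$. As $\Sbar$ is proper, it is covered by finitely many affinoids $U$ as in Proposition \ref{pro:bad}, and we may choose the bases $e$ adapted to the Hodge filtration. On each $U$ the basis gives a generator of $\delta_r$. Its reference norm is bounded from above and away from zero, since $U$ is quasi-compact. By Proposition \ref{pro:bad}, its norm $\|\cdot\|_\sigma$ lies between $p^{-k\beta}$ and $p^{k\beta}$, where $\beta$ is the rank of $\HH$. Hence $\epsilon_\sigma$ is bounded. Altogether,
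\begin{equation}\label{eq:finite}
\text{the finite places contribute $O(1)$ to \eqref{eq:difference}.}
\end{equation}

Finally, let $\ell_\sigma\geq0$ be the archimedean local heights of the divisor $D$. Theorem \ref{thm:hodge}(i) and compactness give $|\epsilon_\sigma(s)|\leq C\log(2+\ell_\sigma(s))$ for $\sigma\colon L\to\C$. Since $D$ is effective and $s\notin D$, we have
$$\frac1{[L:\Q]}\sum_{\sigma\colon L\to\C}\ell_\sigma(s)\leq h_D(s)+C\leq C\big(1+h_A(s)\big).$$
By the concavity of the logarithm, the contribution of the infinite places to \eqref{eq:difference} is at most $C\log(2+h_A(s))$ in absolute value.
\end{proof}

To treat Theorem \ref{thm:A} and Corollary \ref{cor:D} together, let $a=(a_1,\dots,a_w)$ be nonnegative integers, and set
$$\Lambda_a=\bigotimes_r(\det\Fil^r\HH)^{\otimes a_r}\quad\text{and}\quad h_a(X_s)=\sum_ra_r\sum_{j\geq r}h_j(X_s).$$
A closed subset $\Sigma\subseteq S$ is \emph{$a$-flat} if $\kappa_r$ vanishes along every smooth locally closed subvariety of $\Sigma_{\Qb}$, for every $r$ with $a_r>0$.

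\begin{pro}\label{pro:semiample}
Assume that $\Lambda_a$ is semiample, and choose a Weil height $h_{\Lambda_a}\geq0$. Then:
\begin{enumerate}
\item[(i)] $|h_a(X_s)-h_{\Lambda_a}(s)|\leq C\log\big(2+h_{\Lambda_a}(s)\big)$ for all $s\in S(\Qb)$,
\item[(ii)] for all $c$ and $d$, the points $s$ with $[K(s):K]\leq d$ and $h_a(X_s)\leq c$ are contained in an $a$-flat closed subset of $S$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $g\colon\Sbar\to Z$ be the morphism with connected fibres defined by $\Lambda_a$, so that $\Lambda_a^{\otimes m}=g^*B$ for some $m>0$ and an ample line bundle $B$. We may assume that $h_{\Lambda_a}=\frac1mh_B\circ g$, where $h_B\geq0$ is defined by metrics on $B$.

\medskip

\emph{Step 1.}
We claim that the Hodge metric on $g^*B$ is constant along the fibres of $g|_S$.

Fix an embedding $K\to\C$ and a generator $\tau$ of $B$ on an open subset $Z_0\subseteq Z(\C)$. By Theorem \ref{thm:hodge}(ii), the function $\psi=-\log\|g^*\tau\|_H$ is plurisubharmonic on $g^{-1}(Z_0)\setminus D$. Let $q$ be a local monomial equation of $D$. By Theorem \ref{thm:hodge}(i), for every $\eta>0$ the function $\psi+\eta\log|q|$ is locally bounded from above, so it extends across $D$ as a plurisubharmonic function. Apply the maximum principle on a polydisc whose distinguished boundary avoids $D$, and let $\eta\to0$. We find that $\psi$ is locally bounded from above. Hence $\psi$ extends to a plurisubharmonic function on $g^{-1}(Z_0)$. The fibres of $g$ are compact and connected, so this extension is constant on each of them. This proves the claim.

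\medskip

\emph{Step 2.}
Let $s,s'\in S(\Qb)$ with $g(s)=g(s')$, and choose a common field of definition. Compute $h_a-h_{\Lambda_a}$ as in \eqref{eq:difference}, using the metrics pulled back from $B$. These differ from the reference metrics by a bounded amount at finitely many places, so the finite places contribute $O(1)$ by \eqref{eq:finite}. The infinite places contribute the same amount for $s$ and for $s'$ by Step 1. Therefore
\begin{equation}\label{eq:fibre}
|h_a(X_s)-h_a(X_{s'})|\leq C.
\end{equation}

\medskip

\emph{Step 3.}
We claim that every point $z\in g(S(\Qb))$ has a preimage $s'\in S(\Qb)$ with
\begin{equation}\label{eq:lift}
h_A(s')\leq C\big(1+h_B(z)\big).
\end{equation}
By Noetherian induction, it suffices to prove this on a dense open subset of each irreducible closed subvariety $Z'\subseteq Z_{\Qb}$. Since $g(S)$ is constructible, we may assume that it contains the generic point of $Z'$. Choose an irreducible closed subvariety $V\subseteq\Sbar_{\Qb}$ which meets $S$ and is generically finite onto $Z'$. Then $g^*B|_V$ is big, so some multiple of it minus $A|_V$ is effective. Thus \eqref{eq:lift} holds for $s'$ in a dense open subset of $V\cap S$, and the image of this subset contains a dense open subset of $Z'$. The claim follows.

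Now, given $s$, choose $s'$ as in the claim for $z=g(s)$. By \eqref{eq:fibre}, Theorem \ref{thm:E} and \eqref{eq:lift},
$$|h_a(X_s)-h_{\Lambda_a}(s)|\leq C+|h_a(X_{s'})-h_{\Lambda_a}(s')|\leq C\log\big(2+h_B(z)\big).$$
This is (i).

\medskip

\emph{Step 4.}
By (i), an upper bound for $h_a(X_s)$ gives an upper bound for $h_B(g(s))$. By Northcott's theorem, the points in (ii) lie in finitely many fibres of $g$. By Step 1, the Chern form of $\Lambda_a$ vanishes on every smooth subvariety of $S$ contained in a fibre. It is a sum of the semipositive forms in Theorem \ref{thm:hodge}(ii), with coefficients $a_r$. Hence the union of these fibres meets $S$ in an $a$-flat subset, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $a=(1,\dots,1)$. Then $\Lambda_a=\Lambda$ is semiample by Theorem \ref{thm:semiample}(i), and $h=h_a+O(1)$ by \eqref{eq:sum}. We conclude by Proposition \ref{pro:semiample}(i).
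\end{proof}

\section{Finiteness in a family}\label{sec:finiteness}

We call a closed subset \emph{flat} if it is $(1,\dots,1)$-flat. This means that the Hodge filtration is horizontal along each of its smooth subvarieties.

\begin{lem}\label{lem:flat}
Let $f\colon X\to S$ be any family. Then $h(X_s)$ is bounded from below. For all $c$ and $d$, the points $s$ with $[K(s):K]\leq d$ and $h(X_s)\leq c$ lie in finitely many smooth connected locally closed $K$-subschemes of $S$ along which the Hodge filtration is horizontal.
\end{lem}

\begin{proof}
After stratifying, we may assume that $S$ is smooth, connected and affine, and that $f$ has a relative polarisation. Let $S'\to S$ be a connected finite \'etale cover which trivialises the reduction modulo $3$ of $R^wf_*\Z_3/\text{torsion}$. View $S'$ over its field of constants, and compactify it by a simple normal crossings divisor. The local monodromies are quasi-unipotent and congruent to $1$ modulo $3$, hence unipotent. So the family over $S'$ is prepared.

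Points of $S$ lift to points of $S'$ of boundedly larger degree, and the height of the fibre does not change. The lower bound now follows from Theorem \ref{thm:A}. By Proposition \ref{pro:semiample}(ii), the lifts of the points in the statement lie in a flat closed subset of $S'$. Its image in $S$ is again flat, since $S'\to S$ is finite \'etale. It remains to stratify this image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
\emph{Step 1.}
By Lemma \ref{lem:flat} the height is bounded from below, and in (i) and (ii) we may assume that $S$ is smooth and connected and that the Hodge filtration is horizontal. Then parallel transport along any path in $S(\C)$ is an isomorphism of integral Hodge structures. As $S(\C)$ has finitely many components, this proves (i).

\medskip

\emph{Step 2.}
For (ii), let $\Sigma\subseteq S(K)$ be the set of points at which the motive has semistable reduction. We may assume that there is a point $s_0\in\Sigma$, so that $S$ is geometrically connected. Let $H$ be $H^w(X_{s_0}(\C),\Z)$ modulo torsion. The monodromy group $\Gamma\subseteq\GL(H)$ preserves the Hodge metric, hence it is finite. It is therefore also the image of the geometric \'etale fundamental group in $\GL(H\otimes\widehat\Z)$.

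For each $s\in\Sigma$ choose a path from $s$ to $s_0$ in $S(\C)$, taking the constant path for $s_0$. It transports the Galois action on the cohomology of $X_s$ to a representation $\rho_s\colon G_K\to\GL(H\otimes\widehat\Z)$. Each $\rho_s$ is obtained from the monodromy representation of $\pi_1^{\text{\'et}}(S,s_0)$ by composing with a section of the projection to $G_K$. Hence $\rho_{s_0}$ normalises $\Gamma$, and
$$\rho_s(\gamma)=c_s(\gamma)\rho_{s_0}(\gamma)$$
for a continuous cocycle $c_s\colon G_K\to\Gamma$.

\medskip

\emph{Step 3.}
We claim that only finitely many cocycles $c_s$ occur.

Choose a finite extension $K'$ of $K$ such that $\rho_{s_0}(G_{K'})$ centralises $\Gamma$. Then each $c_s$ restricts to a homomorphism on $G_{K'}$. Let $\gamma\in G_{K'}$ belong to an inertia group at a finite place, and let $\ell$ be a prime not below this place. On $H\otimes\Z_\ell$ the elements $\rho_s(\gamma)$ and $\rho_{s_0}(\gamma)$ are unipotent, and they commute since $c_s(\gamma)$ commutes with $\rho_{s_0}(\gamma)$. Thus $c_s(\gamma)$ is unipotent and of finite order, so $c_s(\gamma)=1$.

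Therefore $c_s|_{G_{K'}}$ cuts out an extension of $K'$ of degree at most $|\Gamma|$ which is unramified at all finite places. By the Hermite--Minkowski theorem, there is a finite Galois extension $K''$ of $K$ such that all $c_s$ are trivial on $G_{K''}$. By the cocycle relation they factor through the finite set $G_K/G_{K''}$, which proves the claim.

\medskip

\emph{Step 4.}
Assume that $c_s=c_{s'}$. Then parallel transport from $s$ to $s'$ along the chosen paths is an isomorphism $\alpha$ of integral Hodge structures, and its \'etale realisation is $G_K$-equivariant. On the connected finite cover of $S_\C$ which trivialises $\Gamma$, there is a flat global section of $\operatorname{Hom}(H^w(X_s),R^wf_*\Q)$ which is the identity at one point and $\alpha$ at another. By Deligne's Principle B \cite[Theorem 2.12]{Del82}, a flat section which is absolute Hodge at one point is absolute Hodge at all points. So $\alpha$ is an absolute Hodge cycle. It is fixed by $G_K$, hence it is an isomorphism of integral motives over $K$. Together with Step 3, this proves (ii).
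\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Let $S$ be the space of nonsingular forms of degree $e$, and let $\Phi$ be a geometric component of one of the subschemes given by Lemma \ref{lem:flat}. By the infinitesimal Torelli theorem for hypersurfaces \cite{Gri69}, which holds for our values of $(n,e)$, the kernel of the differential of the period map is the tangent space to the $\GL_{n+2}$-orbit. These orbits have constant dimension. The variety $\Phi$ is connected and everywhere tangent to them, so it lies in a single orbit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Take $a=(0,\dots,0,1)$. Then $\Lambda_a=\lambda$ is semiample by Theorem \ref{thm:semiample}(ii), and the estimate is Proposition \ref{pro:semiample}(i). By Proposition \ref{pro:semiample}(ii), the points in question lie on finitely many smooth connected subvarieties along which $\kappa_n=0$. Contraction with a volume form identifies $H^1(X_s,T_{X_s})$ with $H^1(X_s,\Omega^{n-1}_{X_s})$, and the Kodaira--Spencer map with $\kappa_n$. So on each of these subvarieties the Kodaira--Spencer map vanishes and $h^1(X_s,T_{X_s})$ is constant. The family is then analytically locally trivial there, and its fibres are isomorphic over $\C$, hence over $\Qb$.
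\end{proof}

\end{document}
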